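\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\pr}{pr}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\wto}{\rightsquigarrow}
\newcommand{\pl}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}

\begin{document}

\title[Maximal clones]{Maximal clones: finite generation and near unanimity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper determines which maximal clones on a finite set are finitely generated. Five of the six types in Rosenberg's classification are known to give finitely generated clones. The sixth consists of the clones of monotone operations of bounded posets, and Tardos showed in 1986 that here finite generation can fail. We prove that the clone of a finite bounded poset is finitely generated if and only if it contains a near-unanimity operation. Consequently the property can be decided in polynomial time. The proof builds retracts of powers of a poset and analyses the monotone maps on them. These retracts sit inside product pre-bilattices, of the kind used by Cabrer and Priestley to build natural dualities. Finally we dispense with bounds, and show that if any finite poset has a finitely generated clone then each of its closed intervals admits a near-unanimity operation.
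\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Maximal clones govern functional completeness in many-valued logic: a set of operations on a finite set generates all operations precisely when it lies in no maximal clone. Rosenberg \cite{Ros} showed that maximal clones fall into six types, and Lau \cite{Lau} proved that those of five types are finitely generated. The remaining type consists of the clones $\Pol(P)$ of all monotone operations on a finite bounded poset~$P$. These too are finitely generated when $|P|\leq 7$, but Tardos \cite{Tar} found an eight-element bounded poset whose clone is not. His example left the problem of saying which bounded posets have finitely generated clones.

Work on this problem has proceeded along two lines. The first starts from the fact that a near-unanimity operation guarantees finite generation. Posets admitting such an operation are by now well understood \cite{DHR,McK,ZadJ,LZ,KS}. The second seeks further posets which behave as Tardos's does. Z\'adori \cite{ZadSP} dealt with series-parallel posets, and for the bounded ones his results show that near unanimity is necessary as well as sufficient. Dudakova \cite{Dud} treated posets of width two, and Kunos, Mar\'oti and Z\'adori \cite{KMZ} adapted Tardos's proof to a new family. These results left open whether near unanimity is necessary in general, and even whether finite generation of $\Pol(P)$ is decidable. For the history see \cite{KMZ} and the survey~\cite{Sze}.

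In this paper we show that the two lines meet. Our Finite Generation Theorem (Theorem~\ref{thm:main}) states that, for every finite bounded poset~$P$, the clone $\Pol(P)$ is finitely generated if and only if it contains a near-unanimity operation. This completes the classification of the finitely generated maximal clones, and yields a polynomial-time test (Corollaries~\ref{cor:maximal} and~\ref{cor:decide}).

Our construction has a parallel in the approach to natural dualities taken by Cabrer and Priestley \cite{CP}. They represent a complicated structure as a product built from two simpler ones, and then study the morphisms on it one coordinate at a time. For pre-bilattices the two coordinates are independent, so that a morphism is a pair of unrelated maps \cite[Section~6]{CP}. Our proof resembles this in two ways. Powers of $P$ are hard to describe, so in Section~\ref{sec:retract} we pass to a retract which sits inside the product pre-bilattice of two Boolean lattices, one recording lower bounds and the other upper bounds. The knowledge order determines which elements belong to the retract, and the truth order is its order. Then we replace monotone maps by `weak maps', which act independently on lower and on upper bounds.

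Like Tardos, we construct for each $k$ a set of maps which is closed under the $k$-ary monotone operations but not under all of them. The arguments of \cite{Tar,ZadSP,KMZ}, however, rest on explicit knowledge of the obstructions to extending partial monotone maps into the poset at hand. We need no such description. Its place is taken by an extremal choice (Section~\ref{sec:patterns}) and a random colouring (Section~\ref{sec:retract}), and these are combined in Section~\ref{sec:main}. Section~\ref{sec:beyond} records consequences, and extends the necessity of near unanimity to the closed intervals of an arbitrary finite poset (Theorem~\ref{thm:intervals}).

\section{Monotone clones and the product representation recalled}\label{sec:prelim}

All posets are finite. A poset is \emph{bounded} if it has a least element~$0$ and a greatest element~$1$. A \emph{path} is a sequence in which consecutive elements are comparable or equal, and \emph{components} are defined by means of paths. Products are ordered coordinatewise, with projections~$\pr_i$, and $P^Q$ denotes the set of monotone maps from $Q$ to~$P$, ordered pointwise.

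The clone $\Pol(P)$ consists of all monotone maps $P^n\to P$, for $n\geq1$, and $P$ \emph{admits} the operations in this clone. If $\Pol(P)$ is finitely generated then, for all sufficiently large~$k$, it is generated by its $k$-ary members. This means that each of its $n$-ary members can be obtained from the $n$-ary projections by repeatedly applying $k$-ary monotone operations. An operation $\nu$ of arity at least~$3$ is a \emph{near-unanimity operation} if it takes the value $x$ whenever all its arguments, with at most one exception, equal~$x$. Ternary operations $d_0,\dots,d_m$ are \emph{J\'onsson operations} if
\begin{gather*}
d_0(x,y,z)=x,\qquad d_m(x,y,z)=z,\qquad d_i(x,y,x)=x \quad\text{for all } i,\\
d_i(x,x,z)=d_{i+1}(x,x,z)\ \text{ for $i$ even},\qquad d_i(x,z,z)=d_{i+1}(x,z,z)\ \text{ for $i$ odd}.
\end{gather*}
We call on two known results. The first is a standard consequence of the Baker--Pixley Theorem \cite{BP} (see also \cite{DHR}), and the second is due to Z\'adori \cite{ZadJ}.

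\begin{thm}\label{thm:known}
\leavevmode
\begin{enumerate}
\item[{\upshape(a)}] A clone on a finite set which contains a near-unanimity operation is finitely generated.
\item[{\upshape(b)}] A finite bounded poset which admits J\'onsson operations admits a near-unanimity operation.
\end{enumerate}
\end{thm}

We need the product construction for pre-bilattices \cite{BJR}, \cite[Section~6]{CP} only when both factors are power sets. Let $S$ be the disjoint union of a set $S^-$ of \emph{lower} elements and a set $S^+$ of \emph{upper} elements. The product pre-bilattice $2^{S^-}\odot 2^{S^+}$ consists of the pairs $(L,U)$ with $L\subseteq S^-$ and $U\subseteq S^+$. We identify $(L,U)$ with the subset $L\cup U$ of~$S$. The \emph{knowledge order} is then just inclusion, while the \emph{truth order} is given by
\[
(L,U)\leq_t(L',U')\iff L\subseteq L' \text{ and } U\supseteq U'.
\]

Now let $W$ be a poset and let $W^\pm$ be the disjoint union of two copies $W^-$ and $W^+$ of~$W$. We refer to the elements of $W^\pm$ as \emph{labels} and to those of $2^{W^-}\odot2^{W^+}$ as \emph{places}. The \emph{zone} of a place $\tau=(L,U)$ is the subposet
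\[
I(\tau)=\{\,z\in W\mid a\leq z \text{ for all } a\in L,\ \ z\leq c\text{ for all } c\in U\,\}.
\]
Thus $\tau\subseteq\tau'$ implies $I(\tau)\supseteq I(\tau')$. For $z\in W$ let $\pl z$ be the place $({\downarrow}z,{\uparrow}z)$. Then $z\in I(\tau)$ if and only if $\tau\subseteq\pl z$. A zone is \emph{disconnected} if it has at least two components.

Disconnected zones witness the absence of near-unanimity operations. The next lemma is known in substance from the work of McKenzie \cite{McK} and of Larose and Z\'adori \cite{LZ}. We include its short derivation from Theorem~\ref{thm:known}(b).

\begin{lem}\label{lem:zone}
Let $P$ be a bounded poset which admits no near-unanimity operation. Then $P^{P^2}$ has a disconnected zone.
\end{lem}

\begin{proof}
For $p\in P$, let $l_p(x,y)$ be $p$ if $x,y\geq p$ and $0$ otherwise, and let $u_p(x,y)$ be $p$ if $x,y\leq p$ and $1$ otherwise. The zone $I$ of the place $(\{l_p\mid p\in P\},\{u_p\mid p\in P\})$ is the set of idempotent monotone binary operations. Suppose that it is connected.

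Given $f<f'$ in~$I$, choose a maximal point at which they differ, and raise the value of $f$ there to that of~$f'$. The result is monotone and lies between $f$ and~$f'$. Hence the two projections are joined by a path in $I$ whose consecutive members differ at exactly one point. Suppose that $f<f'$ are consecutive members, differing at $(p,p')$. Then $p\ne p'$, so we can choose $b\in\{p,p'\}$ such that exactly one of $p,p'$ lies in~${\uparrow}b$. Put
\[
d(x,y,z)=\begin{cases} f'(x,z)&\text{if } y\geq b,\\ f(x,z)&\text{otherwise.}\end{cases}
\]
Then $d$ is monotone and $d(x,y,x)=x$. Moreover, one of the binary operations $d(x,x,z)$ and $d(x,z,z)$ is $f$ and the other is~$f'$.

Regard each member of the path as a ternary operation which ignores its middle variable, and insert the corresponding $d$ between consecutive members. Neighbours in the resulting sequence agree on all triples $(x,x,z)$ or on all triples $(x,z,z)$. Repeating terms where necessary, we obtain J\'onsson operations. This contradicts Theorem~\ref{thm:known}(b).
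\end{proof}

\section{Weak maps and separated patterns}\label{sec:patterns}

Our aim in this section is to extract from a disconnected zone a witness to disconnectedness which is as rigid as possible. We first specify the morphisms.

A \emph{weak map} $\phi\colon W\wto W'$ between posets consists of a map $\phi\colon W^\pm\to W'^{\pm}$, taking lower labels to lower labels and upper labels to upper labels, together with a map $\phi^0\colon W\to W'$, such that
\begin{enumerate}
\item[(W1)] $\phi^0(z)\in I(\phi\pl z)$ for every $z\in W$;
\item[(W2)] if $z\leq z'$, then $\phi^0(z)$ and $\phi^0(z')$ lie in the same component of $I(\phi(\pl z\cap\pl{z'}))$.
\end{enumerate}
None of these maps is required to be monotone. Since $z,z'\in I(\tau)$ if and only if $\tau\subseteq\pl z\cap\pl{z'}$, the two conditions together say exactly that, for every place~$\tau$, the map $\phi^0$ carries each component $C$ of $I(\tau)$ into a single component of $I(\phi\tau)$. We denote that component by~$\phi C$; the place will be clear from the context. It follows that weak maps can be composed. A monotone map $g$ will be viewed as the weak map which acts as $g$ on elements and on both kinds of label.

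Let $\Gamma$ be a non-empty finite connected graph and suppose that a place $\tau_s$ of $W$ is assigned to each node~$s$ of~$\Gamma$. A \emph{section} is a choice of a component $C_s$ of each $I(\tau_s)$ such that $C_s\cap C_{s'}\neq\varnothing$ whenever $ss'$ is an edge. The \emph{lift} is the graph on the set $\{(s,z)\mid z\in I(\tau_s)\}$ in which $(s,z)$ is joined to $(s,z')$ when $z,z'$ are comparable, and $(s,z)$ is joined to $(s',z)$ when $ss'$ is an edge. A section $(C_s)$ determines the connected subset $\{(s,z)\mid z\in C_s\}$ of the lift.

A \emph{pattern} $\Pi$ over $W$ consists of $\Gamma$, the places $\tau_s$, and two sections $(C_s)$ and $(D_s)$. It is \emph{separated} if these sections lie in different components of the lift. We write $\Lambda(\Pi)=\bigcup_s\tau_s$ for the set of labels that it uses. A disconnected zone provides a separated pattern with a single node. The restriction of a separated pattern to a non-empty connected subgraph is again separated.

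A weak map $\phi\colon W\wto W'$ takes $\Pi$ to the pattern $\phi\Pi$ over $W'$ with the same graph, with places $\phi\tau_s$ and with sections $(\phi C_s)$ and $(\phi D_s)$. The map $(s,z)\mapsto(s,\phi^0(z))$ sends the two ends of each edge of the first lift into a single component of the second. Hence
\begin{equation}\label{eq:reflect}
\text{if $\phi\Pi$ is separated, then $\Pi$ is separated.}
\end{equation}
For the projections from a product there is a partial converse.

\begin{lem}\label{lem:product}
If $\Pi$ is a separated pattern over $W^k$, then $\pr_j\Pi$ is separated for some $j\in\{1,\dots,k\}$.
\end{lem}

\begin{proof}
We have $I(\tau_s)=\prod_jI(\pr_j\tau_s)$, and the components of a product are the products of components. So, for $0\leq j\leq k$, the sets
\[
E^j_s=\pr_1D_s\times\dots\times\pr_jD_s\times\pr_{j+1}C_s\times\dots\times\pr_kC_s
\]
form a section $E^j$, with $E^0_s=C_s$ and $E^k_s=D_s$. It suffices to prove that $E^{j-1}$ and $E^j$ lie in the same component of the lift whenever $\pr_j\Pi$ is not separated.

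For a point $(s,y)$ of the lift of $\pr_j\Pi$, let $B(s,y)$ be the set of all $(s,z)$ such that $z_j=y$ and $z_i\in\pr_iE^j_s$ for $i\neq j$. This is a non-empty connected subset of the lift of~$\Pi$. If $y,y'$ are comparable, then an edge joins $B(s,y)$ to $B(s,y')$. If $(s,y)$ and $(s',y)$ are joined, then an edge joins $B(s,y)$ to $B(s',y)$, because $E^j_s\cap E^j_{s'}\ne\varnothing$. Finally, $B(s,y)$ lies in $E^{j-1}$ if $y\in\pr_jC_s$ and lies in $E^j$ if $y\in\pr_jD_s$. A path between the sections of $\pr_j\Pi$ therefore gives one between $E^{j-1}$ and~$E^j$.
\end{proof}

We next consider the effect of changing the image of one label. Two weak maps $\phi,\phi'\colon W\wto W'$ are \emph{adjacent} if they differ on at most one label and $\phi C\cap\phi'C\neq\varnothing$ for every place $\tau$ and every component $C$ of~$I(\tau)$. A \emph{star} $\Phi\colon W\wto W'$ is a family of weak maps $\phi_v$, indexed by a finite set $V\cup\{*\}$, in which each $\phi_v$ is adjacent to~$\phi_*$. The star is \emph{flat on} a set $\Lambda$ of labels if all the $\phi_v$ agree on~$\Lambda$.

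Given a pattern $\Pi$ over~$W$, take disjoint copies of the patterns $\phi_v\Pi$, with nodes $(s,v)$, and join $(s,*)$ to $(s,v)$ for all $s$ and all $v\in V$. Adjacency ensures that the result is a pattern over~$W'$. We denote it by~$\Phi\Pi$. For any weak map $\psi$ defined on~$W'$, the composites $\psi\phi_v$ form a star $\psi\Phi$, and $(\psi\Phi)\Pi=\psi(\Phi\Pi)$.

\begin{lem}\label{lem:flat}
If $\Phi$ is flat on $\Lambda(\Pi)$ and $\phi_*\Pi$ is separated, then $\Phi\Pi$ is separated.
\end{lem}

\begin{proof}
The place at $(s,v)$ is $\phi_*\tau_s$ for every~$v$. So $((s,v),z)\mapsto(s,z)$ maps the lift of $\Phi\Pi$ to that of $\phi_*\Pi$, and sends each edge to an edge or to a point. A path between the two sections of $\Phi\Pi$ may be taken to begin and end over nodes of the form $(s,*)$. Its image would join the sections of~$\phi_*\Pi$.
\end{proof}

The following proposition provides a converse, for a suitably chosen pattern and up to composition with a weak map.

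\begin{prop}\label{prop:extremal}
Assume that $W$ has a disconnected zone. Then there is a separated pattern $\Pi$ over $W$ with the following property. For every star $\Phi\colon W\wto W$ such that $\Phi\Pi$ is separated, there is a weak map $\psi\colon W\wto W$ such that $\psi\phi_*\Pi$ is separated and $\psi\Phi$ is flat on~$\Lambda(\Pi)$.
\end{prop}

\begin{proof}
Call a pattern $\Pi$ over $W$ \emph{tight} if it is separated and every weak map $\phi\colon W\wto W$ for which $\phi\Pi$ is separated is injective on $\Lambda(\Pi)$. Every separated pattern $\Pi'$ over $W$ has a tight image: among the separated patterns of the form $\psi\Pi'$, with $\psi\colon W\wto W$, take one which uses the fewest labels. In particular tight patterns exist. No pattern uses more than $2|W|$ labels, so we may choose a tight pattern $\Pi$ for which $\Lambda=\Lambda(\Pi)$ has the greatest possible size.

Suppose that $\Phi\Pi$ is separated and choose $\psi$ such that $\psi\Phi\Pi$ is tight. For $v\in V\cup\{*\}$ the pattern $\psi\phi_v\Pi$ is a restriction of $\psi\Phi\Pi$, and so is separated. Since $\Pi$ is tight, $\psi\phi_v$ is injective on~$\Lambda$. On the other hand, by the choice of~$\Pi$, the set
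\[
\Lambda(\psi\Phi\Pi)=\bigcup\nolimits_{v}\psi\phi_v(\Lambda)
\]
has at most $|\Lambda|$ elements. Thus $\psi\phi_v$ and $\psi\phi_*$ restrict to injections of $\Lambda$ with the same image. They differ on at most one label, and therefore they agree on~$\Lambda$.
\end{proof}

\section{Retracts of powers}\label{sec:retract}

Throughout this section $W$ is a fixed bounded poset. We shall construct a poset $X$ and a monotone map $F\colon X\to W$ which will turn out to be hard to generate.

Let $N\geq2$. For each label $w\in W^\pm$ take a set $V_w$ of $N$ \emph{vertices}, these sets being disjoint, and let $V$ be their union. A vertex $v\in V_w$ is said to have label~$w$. It is lower or upper according as $w$ is, and $\ell(v)$ denotes the element of $W$ of which $w$ is a copy. This gives a partition $V=V^-\cup V^+$. We reserve $a,a'$ for lower vertices and $c,c'$ for upper ones.

Let $\chi$ assign a \emph{colour} in $W$ to each \emph{triple}, that is, to each three-element subset of~$V$. A \emph{quadruple} is a set of two lower and two upper vertices. It is \emph{admissible} if its vertices can be named $a,a',c,c'$ in such a way that, for some $z\in W$,
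\begin{equation}\label{eq:admissible}
\begin{gathered}
\chi(aa'c)=\chi(aa'c')=\chi(a'cc')=z,\qquad \chi(acc')\leq z,\\
\ell(a),\ell(a')\leq z\leq\ell(c),\ell(c').
\end{gathered}
\end{equation}
Let $X$ be the set of those $(L,U)\in2^{V^-}\odot2^{V^+}$ such that $\ell(a)\leq\ell(c)$ for all $a\in L$ and $c\in U$, and such that every quadruple contained in $L\cup U$ is admissible. Then $X$ is a down-set in the knowledge order. \emph{We equip $X$ with the truth order.} It has least element $(\varnothing,V^+)$ and greatest element $(V^-,\varnothing)$.

Each vertex is represented by an element of~$X$, namely
\[
\hat a=(\{a\},\{c\mid\ell(a)\leq\ell(c)\})\quad\text{or}\quad \hat c=(\{a\mid \ell(a)\leq\ell(c)\},\{c\}).
\]
For $\sigma\in X$ we have
\begin{equation}\label{eq:hat}
a\in\sigma\iff\hat a\leq_t\sigma\qquad\text{and}\qquad c\in\sigma\iff\sigma\leq_t\hat c.
\end{equation}
We call a map on $X$ \emph{local} if there is a set $q$ of at most four vertices such that the value at $\sigma$ depends only on $\sigma\cap q$. The proof of the next lemma is an instance of the method of holes from the theory of order varieties~\cite{NR}.

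\begin{lem}\label{lem:retract}
Let $P$ be a bounded poset which is not a lattice. Then there are $n\geq1$ and monotone maps $e\colon X\to P^n$ and $r\colon P^n\to X$ such that $r\circ e$ is the identity and every coordinate of $e$ is local.
\end{lem}

\begin{proof}
Some pair $\beta,\beta'\in P$ has two distinct minimal upper bounds $\gamma,\gamma'$. No element lies above both $\beta$ and $\beta'$ and below both $\gamma$ and~$\gamma'$.

The map $e$ has one coordinate for each vertex and one for each inadmissible quadruple. Put $e_a(\sigma)=1$ if $a\in\sigma$ and $e_a(\sigma)=0$ otherwise. Put $e_c(\sigma)=0$ if $c\in\sigma$ and $e_c(\sigma)=1$ otherwise. An inadmissible quadruple $q=\{a,a',c,c'\}$ is contained in no member of~$X$, so we may define
\[
e_q(\sigma)=\begin{cases}
1&\text{if } c,c'\notin\sigma,\\
\gamma&\text{if } c\in\sigma,\ c'\notin\sigma,\\
\gamma'&\text{if } c\notin\sigma,\ c'\in\sigma,\\
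\beta&\text{if } \sigma\cap q=\{a,c,c'\},\\
\beta'&\text{if } \sigma\cap q=\{a',c,c'\},\\
0&\text{if } \sigma\cap q=\{c,c'\}.
\end{cases}
\]
All these maps are monotone and local, and the vertex coordinates make $e$ an order-embedding. For $\xi\in P^n$ let
\[
r(\xi)=\bigl(\{a\mid e(\hat a)\leq\xi\},\ \{c\mid \xi\leq e(\hat c)\}\bigr).
\]
This is monotone for the truth order, and $r(e(\sigma))=\sigma$ by~\eqref{eq:hat}.

It remains to see that $r(\xi)\in X$. If $a,c\in r(\xi)$ then $\hat a\leq_t\hat c$, whence $\ell(a)\leq\ell(c)$. If $r(\xi)$ contained an inadmissible quadruple $q$ as above, we would have $\beta\leq e_q(\hat a)\leq\xi_q\leq e_q(\hat c)\leq\gamma$, and likewise $\beta'\leq\xi_q\leq\gamma'$. This is impossible.
\end{proof}

The conditions in \eqref{eq:admissible} are designed so that the colours assemble into a monotone map.

\begin{lem}\label{lem:F}
There is a monotone map $F\colon X\to W$ given by
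\[
F(L,U)=\begin{cases}
0&\text{if } L=\varnothing,\\
\ell(a)&\text{if } L=\{a\},\\
1&\text{if } |L|\geq2 \text{ and } U=\varnothing,\\
\ell(c)&\text{if } |L|\geq2\text{ and } U=\{c\},\\
\max\{\chi(aa'c)\mid a,a'\in L,\ a\ne a',\ c\in U\}&\text{if } |L|,|U|\geq2.
\end{cases}
\]
It satisfies $F(\hat v)=\ell(v)$ for every vertex~$v$.
\end{lem}

\begin{proof}
Suppose that $|L|,|U|\geq2$, and fix distinct $c,c'\in U$. By \eqref{eq:admissible}, the colours $\chi(acc')$ with $a\in L$ form a chain, and every $\chi(aa'c)$ with $a,a'\in L$ belongs to it. Also $\chi(aa'c)$ does not depend on the choice of $c\in U$. So the maximum exists, and it is unchanged when $U$ is replaced by a subset with at least two elements. By \eqref{eq:admissible} again, it lies above $\ell(a)$ for all $a\in L$ and below $\ell(c)$ for all $c\in U$.

These observations, and the inequalities $\ell(a)\leq\ell(c)$ in the definition of~$X$, show that the value of $F$ can only rise when $L$ is enlarged with $U$ fixed, or when $U$ is reduced with $L$ fixed. If $(L,U)\leq_t(L',U')$ in~$X$, then $(L,U')\in X$, and so $F(L,U)\leq F(L,U')\leq F(L',U')$. The last assertion holds because $\hat c$ has at least $N\geq 2$ lower vertices.
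\end{proof}

We now describe the elements of $X$ on which maps will be tested. Let
\[
T=\prod\nolimits_{w\in W^\pm}(V_w\times V_w).
\]
Its members are tuples of $m=4|W|$ vertices, two with each label. The \emph{density} of $\cA\subseteq T$ is $|\cA|/|T|$. Let $z\in W$ and $v\in V$. We say that $x\in T$ is \emph{$(z,v)$-pure} if $v$ and the entries of $x$ are $m+1$ distinct vertices and all their triples have colour~$z$. A pair $(x,y)\in T^2$ is \emph{$(z,v)$-linked} if $v$ and the entries of $x$ and $y$ are $2m+1$ distinct vertices, and each of their triples which meets both $x$ and $y$ has colour~$z$. For a place~$\tau$, let $x_v[\tau]$ consist of those vertices, among $v$ and the entries of~$x$, whose labels belong to~$\tau$.

We also allow $v$ to be the symbol~$*$, in which case the extra vertex is simply omitted from these definitions. Thus $(z,v)$-pure implies $(z,*)$-pure, and likewise for linked pairs. If $x$ is $(z,v)$-pure and $\tau\subseteq\pl z$, then $x_v[\tau]\in X$. Moreover $F(x_v[\pl z])=z$, since $\pl z$ contains both copies of~$z$.

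\begin{lem}\label{lem:path}
Let $z\leq z'$, let $\tau\subseteq\pl z\cap\pl{z'}$ and let $v\in V\cup\{*\}$. Assume that $x$ is $(z,v)$-pure, that $y$ is $(z',v)$-pure and that $(x,y)$ is $(z',v)$-linked. Then there is a path in $X$ from $x_v[\pl z]$ to $y_v[\pl{z'}]$, each member of which contains $x_v[\tau]$ or $y_v[\tau]$.
\end{lem}

\begin{proof}
Whenever $(L,U)\subseteq(L_1,U_1)\in X$, we have a path $(L,U)\leq_t(L_1,U)\geq_t(L_1,U_1)$ in $X$ whose members all contain $(L,U)$. So it suffices to join $(L,U)=x_v[\tau]$ to $(L',U')=y_v[\tau]$. We use
\[
(L,U)\ \leq_t\ (L\cup L',U)\ \geq_t\ (L',U\cup U')\ \leq_t\ (L',U'),
\]
and must check that the two middle terms belong to~$X$.

Among the vertices involved, $\ell(a)\leq z$ for each lower~$a$, and $z'\leq\ell(c)$ for each upper~$c$. A triple of these vertices has colour $z'$ if it contains an entry of~$y$, and colour $z$ otherwise. Hence a quadruple of them is admissible if it contains no entry of~$y$. It is also admissible if one of its lower vertices is an entry of~$y$: take that vertex as $a'$ in~\eqref{eq:admissible}. Every quadruple in $(L\cup L',U)$ is of one of these kinds, since $U$ contains no entry of~$y$. Every quadruple in $(L',U\cup U')$ is of the second kind, since all vertices of $L'$ other than $v$ are entries of~$y$.
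\end{proof}

To apply Lemma~\ref{lem:path} we need a good supply of pure tuples and linked pairs. A random colouring provides this. We use McDiarmid's inequality \cite{McD}: if $Y$ is a function of independent random variables, and changing the $i$th variable changes $Y$ by at most~$b_i$, then
\[
\Pr(|Y-\mathbb EY|\geq\eta)\leq2\exp\bigl(-2\eta^2/\textstyle\sum_ib_i^2\bigr).
\]
The argument for (R2) below is the four-cycle count familiar from the theory of quasi-random graphs \cite{CGW}.

\begin{lem}\label{lem:random}
For every positive integer $M$ there is $\epsilon>0$ such that, for all sufficiently large~$N$, some colouring $\chi$ satisfies the following conditions for all $z\in W$ and $v\in V\cup\{*\}$.
\begin{enumerate}
\item[{\upshape(R1)}] If $A_w\subseteq V_w$ and $|A_w|\geq N/M$ for every label~$w$, then the set of $(z,v)$-pure tuples with all their entries in $\bigcup_wA_w$ has density at least~$M\epsilon$.
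\item[{\upshape(R2)}] If $\cA,\cB\subseteq T$ both have density at least~$\epsilon$, then $\cA\times\cB$ contains a $(z,v)$-linked pair.
\end{enumerate}
\end{lem}

\begin{proof}
It is enough to treat $v\in V$. Put $\delta=|W|^{-\binom{m+1}3}M^{-m}$ and $\epsilon=\delta/(2M)$. Colour the triples independently and uniformly at random. Implied constants below depend only on $W$ and~$M$.

Fix~$v$. Suppose that $Y$ is an average, over $T$ or over~$T^4$, of quantities in $[-1,1]$, each depending only on the colours of triples formed from $v$ and the entries of the tuples concerned. Each of the $O(N^3)$ triples which avoid $v$ affects a proportion $O(N^{-3})$ of these quantities. Each of the $O(N^2)$ triples which contain $v$ affects a proportion $O(N^{-2})$. So $\sum b_i^2=O(N^{-2})$, and there is a constant $b>0$ such that
\begin{equation}\label{eq:conc}
\Pr(|Y-\mathbb EY|\geq\eta)\leq2\exp(-b\eta^2N^2).
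\end{equation}

The density in (R1) is such an average, and its expectation is at least $\delta-O(1/N)$. There are only $2^{O(N)}$ choices of $z$, $v$ and the sets~$A_w$. By \eqref{eq:conc}, condition (R1) holds with probability tending to~$1$.

For (R2), fix $z$ and~$v$. Call $(x,y)$ \emph{proper} if $v$ and the entries of $x$ and $y$ are all distinct. Every proper pair has the same probability $\kappa>0$ of being $(z,v)$-linked, and $\kappa$ does not depend on~$N$. Let $K(x,y)$ be $1-\kappa$ if $(x,y)$ is $(z,v)$-linked, $-\kappa$ if it is proper but not linked, and $0$ if it is not proper. Put
\[
Y=|T|^{-4}\sum_{x,x',y,y'\in T}K(x,y)K(x,y')K(x',y)K(x',y').
\]
When $v$ and the entries of $x,x',y,y'$ are all distinct, the four factors have mean zero and depend on disjoint sets of triples. Hence $\mathbb EY=O(1/N)$. By \eqref{eq:conc}, with probability tending to $1$ we have $Y<(\kappa\epsilon^2/2)^4$ for all $z$ and~$v$. Two applications of the Cauchy--Schwarz inequality then give, for all $\cA,\cB\subseteq T$,
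\[
\Bigl|\,|T|^{-2}\sum_{x\in\cA,\,y\in\cB}K(x,y)\Bigr|\leq Y^{1/4}<\kappa\epsilon^2/2.
\]
If $\cA$ and $\cB$ had density at least $\epsilon$ and there were no linked pair in $\cA\times\cB$, the left-hand side would be at least $\kappa(\epsilon^2-O(1/N))$. For large $N$ this is a contradiction.
\end{proof}

It matters that (R1) holds for \emph{every} vertex~$v$, however the sets $A_w$ are chosen. This is the reason for colouring triples. Had we coloured pairs, the sets $A_w$ could have avoided all the vertices joined to $v$ in a given colour.

\section{Finite generation and near unanimity}\label{sec:main}

We now bring the two preceding sections together. Let $W$ be a bounded poset with a disconnected zone, and let $k\geq1$. Put $M=|W|^k$ and take $\epsilon$, $N$ and $\chi$ as in Lemma~\ref{lem:random}, with $N>8/\epsilon$. These determine $X$ and~$F$.

Let $H\colon X\to W'$ be a monotone map into some poset. For a vertex~$v$, let $H^\sharp(v)\in W'^\pm$ be the lower or the upper copy of $H(\hat v)$, according as $v$ is lower or upper. By~\eqref{eq:hat},
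\begin{equation}\label{eq:sharp}
H(\sigma)\in I(H^\sharp\sigma)\quad\text{for all }\sigma\in X.
\end{equation}
We say that $u\in W'$ is \emph{$z$-typical} for $H$ if the set of $(z,*)$-pure tuples $x$ with $H(x_*[\pl z])=u$ has density at least~$\epsilon$. Our first step is to condense $H$ into a star.

\begin{lem}\label{lem:star}
Let $H\colon X\to W'$ be monotone, where $|W'|\leq M$. Then there is a star $\Phi\colon W\wto W'$, indexed by $V\cup\{*\}$, such that
\begin{enumerate}
\item[{\upshape(a)}] $\phi_v(w)=H^\sharp(v)$ for every label $w$ and every $v\in V_w$;
\item[{\upshape(b)}] $\phi_v(w)\in H^\sharp(V_w)$ for every label $w$ and every $v\in V\cup\{*\}$;
\item[{\upshape(c)}] $\phi_*^0(z)$ is $z$-typical for~$H$, for every $z\in W$.
\end{enumerate}
\end{lem}

\begin{proof}
For each label $w$ choose $A_w\subseteq V_w$, of size at least $N/M$, on which $H^\sharp$ is constant, and let $\phi_*(w)$ be its value there. For $v\in V$, obtain the action of $\phi_v$ on labels from that of $\phi_*$ by changing the value at the label of $v$ to $H^\sharp(v)$.

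Now let $z\in W$ and $v\in V\cup\{*\}$. By (R1) there is a set $\cA(z,v)$ of density at least~$\epsilon$, consisting of $(z,v)$-pure tuples with entries in $\bigcup_wA_w$, on which $H(x_v[\pl z])$ is constant. Let $\phi_v^0(z)$ be this constant value. Conditions (a)--(c) then hold.

Suppose that $x$ has its entries in $\bigcup_wA_w$, that $\sigma\in X$ and that $\tau$ is a place. If $\sigma\supseteq x_v[\tau]$, then $H^\sharp\sigma\supseteq\phi_v\tau$. Thus \eqref{eq:sharp} gives
\begin{equation}\label{eq:full}
\sigma\supseteq x_v[\tau]\ \Longrightarrow\ H(\sigma)\in I(\phi_v\tau).
\end{equation}
Taking $\tau=\pl z$ proves (W1) for~$\phi_v$. For (W2), let $z\leq z'$ and $\tau=\pl z\cap\pl{z'}$. By (R2) there is a $(z',v)$-linked pair in $\cA(z,v)\times\cA(z',v)$. Apply $H$ to the path supplied by Lemma~\ref{lem:path}. By \eqref{eq:full}, the result is a path in $I(\phi_v\tau)$ from $\phi_v^0(z)$ to $\phi_v^0(z')$. So each $\phi_v$ is a weak map.

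Finally we check that $\phi_v$ is adjacent to $\phi_*$ for $v\in V$. Let $C$ be a component of a zone $I(\tau)$ and let $z\in C$, so that $\tau\subseteq\pl z$. Choose a $(z,*)$-linked pair $(x,y)$ in $\cA(z,v)\times\cA(z,*)$. Lemma~\ref{lem:path} gives a path from $x_*[\pl z]$ to $y_*[\pl z]$ whose members contain $x_*[\tau]$ or $y_*[\tau]$. We may put $x_v[\pl z]$ at the front of this path, since it is obtained from $x_*[\pl z]$ by adding at most one vertex. Applying $H$, and using \eqref{eq:full} with $*$ in place of~$v$, we find that $\phi^0_v(z)\in\phi_*C$. As $\phi_v^0(z)\in\phi_vC$ too, the proof is complete.
\end{proof}

Fix a pattern $\Pi$ over $W$ as in Proposition~\ref{prop:extremal}, with places~$\tau_s$, and put $\Lambda=\Lambda(\Pi)$. We call a monotone map $G\colon X\to W$ \emph{critical} if there are weak maps $\psi,\lambda\colon W\wto W$ such that
\begin{enumerate}
\item[(C1)] $\lambda\Pi$ is separated;
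\item[(C2)] $\psi(G^\sharp(v))=\lambda(w)$ for every $w\in\Lambda$ and every $v\in V_w$;
\item[(C3)] for every $z\in W$ there is an element~$u$, $z$-typical for~$G$, with $\lambda^0(z)=\psi^0(u)$.
\end{enumerate}
Condition (C2) allows no exceptional vertices. A pigeonhole argument alone would pass such a condition from a composite map to one of its arguments only on a fraction of the vertices, and the loss would accumulate over a long sequence of compositions. In the next lemma Proposition~\ref{prop:extremal} makes good the loss at every step.

\begin{lem}\label{lem:descent}
Let $H_1,\dots,H_k\colon X\to W$ and $g\colon W^k\to W$ be monotone. If the map $G=g(H_1,\dots,H_k)$ is critical, then so is some~$H_j$.
\end{lem}

\begin{proof}
Let $\psi$ and $\lambda$ witness that $G$ is critical. Apply Lemma~\ref{lem:star} to the map $H=(H_1,\dots,H_k)$ to obtain a star $\Phi\colon W\wto W^k$. Let $\Theta=\psi g\Phi$, with members $\theta_v=\psi g\phi_v$. Since $G^\sharp=g\circ H^\sharp$, conditions (b) and (C2) show that every $\theta_v$ agrees with $\lambda$ on~$\Lambda$. In particular $\Theta$ is flat on~$\Lambda$.

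We claim that $\theta_*\Pi=\lambda\Pi$. These patterns have the same places. To see that they have the same sections it suffices to prove, for each node $s$ and each $z\in I(\tau_s)$, that $\theta_*^0(z)$ and $\lambda^0(z)$ lie in the same component of $I(\lambda\tau_s)$. By~(c), the element $g(\phi_*^0(z))$ is $z$-typical for~$G$. So, by (C3), both $\theta_*^0(z)$ and $\lambda^0(z)$ are images under $\psi^0$ of elements which are $z$-typical for~$G$. From (R2) and Lemma~\ref{lem:path} we obtain a path in $X$ whose ends are sent by $\psi^0\circ G$ to $\theta_*^0(z)$ and $\lambda^0(z)$, and whose members meet $V_w$ for every $w\in\tau_s$.

Let $\sigma=(L,U)\leq_t\sigma'=(L',U')$ be consecutive members of this path. Then $\sigma\cap\sigma'=(L,U')$ also meets $V_w$ for every $w\in\tau_s$. Hence $\psi G^\sharp(\sigma\cap\sigma')\supseteq\lambda\tau_s$, by~(C2). By \eqref{eq:sharp}, the comparable elements $G(\sigma)$ and $G(\sigma')$ both belong to $I(G^\sharp(\sigma\cap\sigma'))$. Since $\psi$ is a weak map, their images under $\psi^0$ lie in one component of $I(\psi G^\sharp(\sigma\cap\sigma'))$, and so in one component of $I(\lambda\tau_s)$. This proves the claim.

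By (C1) and Lemma~\ref{lem:flat}, the pattern $\Theta\Pi$ is separated. Therefore $\Phi\Pi$ is separated, by~\eqref{eq:reflect}. By Lemma~\ref{lem:product} there is $j$ such that $(\pr_j\Phi)\Pi$ is separated. Proposition~\ref{prop:extremal} now yields a weak map $\psi'\colon W\wto W$ such that $\psi'\pr_j\Phi$ is flat on $\Lambda$ and $\lambda'\Pi$ is separated, where $\lambda'=\psi'\pr_j\phi_*$.

The maps $\psi'$ and $\lambda'$ witness that $H_j$ is critical. We have just obtained (C1). For $w\in\Lambda$ and $v\in V_w$, condition (a) and flatness give
\[
\psi'(H_j^\sharp(v))=\psi'\pr_j\phi_v(w)=\psi'\pr_j\phi_*(w)=\lambda'(w),
\]
which is (C2). Lastly $\pr_j\phi_*^0(z)$ is $z$-typical for~$H_j$, by~(c), and this gives~(C3).
\end{proof}

Let $\cG$ be the smallest set of monotone maps from $X$ to $W$ which contains all the local monotone maps and is closed under the $k$-ary monotone operations of~$W$, applied pointwise.

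\begin{prop}\label{prop:core}
The map $F$ does not belong to~$\cG$.
\end{prop}

\begin{proof}
Suppose that $G$ is local, with $G(\sigma)$ depending only on $\sigma\cap q$, where $|q|\leq4$. The tuples with an entry in $q$ have density at most $8/N<\epsilon$. Thus, for every~$z$, the only element which can be $z$-typical for $G$ is $G(\varnothing,\varnothing)$. If (C3) holds then $\lambda^0$ is constant, so the two sections of $\lambda\Pi$ coincide and (C1) fails. Hence no local map is critical. By Lemma~\ref{lem:descent}, no member of $\cG$ is critical.

However $F$ is critical, with both $\psi$ and $\lambda$ taken to be the identity. Indeed $\Pi$ is separated, $F^\sharp(v)$ is the label of~$v$ by Lemma~\ref{lem:F}, and $z$ is $z$-typical for $F$ by~(R1).
\end{proof}

We can now prove our principal result. We apply Proposition~\ref{prop:core} to $P^{P^2}$, the free algebra on two generators in the variety generated by $(P;\Pol(P))$.

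\begin{thm}[Finite Generation Theorem]\label{thm:main}
Let $P$ be a finite bounded poset. The following are equivalent:
\begin{enumerate}
\item[{\upshape(1)}] $\Pol(P)$ is finitely generated;
\item[{\upshape(2)}] $P^{P^2}$ has no disconnected zone;
\item[{\upshape(3)}] $P$ admits a near-unanimity operation.
\end{enumerate}
\end{thm}

\begin{proof}
Lemma~\ref{lem:zone} shows that (2) implies (3), and Theorem~\ref{thm:known}(a) that (3) implies~(1). Suppose for a contradiction that $\Pol(P)$ is generated by its $k$-ary members and that the bounded poset $W=P^{P^2}$ has a disconnected zone. Then $P$ is not a lattice, since otherwise $W$ would be a lattice and each non-empty zone would have a least element.

Construct $X$, $F$ and $\cG$ from $W$ and~$k$, and take $e\colon X\to P^n$ and $r\colon P^n\to X$ from Lemma~\ref{lem:retract}. For each $(n+2)$-ary $h\in\Pol(P)$, define a monotone map $\tilde h\colon X\to W$ by
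\begin{equation}\label{eq:tilde}
\tilde h(\sigma)(p,p')=h(p,p',e(\sigma)).
\end{equation}
If $h$ is one of the first two projections, then $\tilde h$ is constant. If $h$ is any other projection, then $\tilde h$ factors through a coordinate of~$e$. In both cases $\tilde h$ is local. If $h=g(h_1,\dots,h_k)$, then $\tilde h=g(\tilde h_1,\dots,\tilde h_k)$, where $g$ now acts pointwise as a monotone operation on~$W$. It follows that $\tilde h\in\cG$ for every~$h$.

But $h(p,p',\xi)=F(r(\xi))(p,p')$ defines an $(n+2)$-ary monotone operation on $P$ with $\tilde h=F$. This contradicts Proposition~\ref{prop:core}.
\end{proof}

\section{Maximal clones, and posets without bounds}\label{sec:beyond}

We first return to the problem with which we began. The clone of a bounded poset with at least two elements is maximal \cite{Ros}, and every maximal clone on a finite set which is not of this form is finitely generated \cite{Lau}. Theorem~\ref{thm:main} supplies the missing case.

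\begin{coro}\label{cor:maximal}
A maximal clone on a finite set fails to be finitely generated if and only if it is the clone of a bounded poset which admits no near-unanimity operation.
\end{coro}

The criterion is effective, and it has other algebraic forms. Larose and Z\'adori \cite{LZ} proved that a finite connected poset $P$ admits a near-unanimity operation if and only if the variety generated by $(P;\Pol(P))$ is congruence modular, and if and only if this variety is congruence distributive. Kun and Szab\'o \cite{KS} showed that these conditions can be tested in time polynomial in~$|P|$.

\begin{coro}\label{cor:decide}
The clone of a finite bounded poset $P$ is finitely generated if and only if $(P;\Pol(P))$ generates a congruence modular, equivalently a congruence distributive, variety. Whether this is so can be decided in polynomial time.
\end{coro}

We also obtain closure properties which are not apparent from the definition of finite generation.

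\begin{coro}\label{cor:closure}
The class of finite bounded posets with finitely generated clones is closed under finite products, under retracts, and under $P\mapsto P^Q$ for every finite poset~$Q$.
\end{coro}

\begin{proof}
Adding a dummy variable to a near-unanimity operation gives another one. So finitely many posets in the class admit such operations of a common arity, and these act coordinatewise on the product. A near-unanimity operation on $P$ acts pointwise on~$P^Q$, and composing it with a retraction gives one on the retract.
\end{proof}

Theorem~\ref{thm:main} does not hold for posets in general. Crowns have finitely generated clones but admit no near-unanimity operation \cite{DR}. Nonetheless the obstruction we have found persists wherever bounds are present. A \emph{closed interval} of a poset $P$ is a subposet $[p_0,p_1]={\uparrow}p_0\cap{\downarrow}p_1$ with $p_0\leq p_1$. It is a retract of~$P$: send the elements outside ${\uparrow}p_0$ to~$p_0$, and those of ${\uparrow}p_0\setminus{\downarrow}p_1$ to~$p_1$. The proof of Theorem~\ref{thm:main} adapts, once all the relevant closed intervals have been gathered into a single product.

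\begin{thm}\label{thm:intervals}
Let $P$ be any finite poset. If $\Pol(P)$ is finitely generated, then every closed interval of $P$ admits a near-unanimity operation.
\end{thm}

\begin{proof}
Suppose that the closed interval $R$ admits none, so that in particular it is not a lattice. Let $\rho\colon P\to R$ be a retraction. Put $Z=P^{R^2}$, let $\cJ$ be the set of closed intervals of~$Z$, and let $W=\prod_{J\in\cJ}J$. Then $W$ is bounded. One of its factors is $R^{R^2}$, which has a disconnected zone by Lemma~\ref{lem:zone}. The product of this zone with all the other factors is a disconnected zone of~$W$. Let $\iota\colon Z\to W$ be a monotone map whose $J$th coordinate is a retraction onto~$J$, for each~$J$.

Choose $k\geq|\cJ|$ such that $\Pol(P)$ is generated by its $k$-ary members. Construct $X$, $F$ and $\cG$ from $W$ and~$k$, and take $e\colon X\to R^n$ and $r\colon R^n\to X$ from Lemma~\ref{lem:retract}. For $(n+2)$-ary $h\in\Pol(P)$, define $\tilde h\colon X\to Z$ by \eqref{eq:tilde}, with $p,p'\in R$. Since $X$ is bounded, $\tilde h$ takes its values in some $J\in\cJ$, and then $\tilde h=\pr_J\iota\tilde h$.

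We claim that $\iota\tilde h\in\cG$ for every~$h$. If $h$ is a projection then $\iota\tilde h$ is local. If $h=g(h_1,\dots,h_k)$ and $\tilde h_i$ takes its values in~$J_i$, then $\iota\tilde h$ is obtained from $\iota\tilde h_1,\dots,\iota\tilde h_k$ by applying the monotone operation
\[
(u_1,\dots,u_k)\mapsto\iota\bigl(g(\pr_{J_1}u_1,\dots,\pr_{J_k}u_k)\bigr)
\]
of~$W$. The claim follows by induction.

For $J\in\cJ$ define $h_J\in\Pol(P)$ by
\[
h_J(p,p',\xi)=\bigl(\pr_JF(r(\rho\xi))\bigr)(\rho p,\rho p'),
\]
where $\rho$ acts on $\xi$ coordinatewise. Then $\tilde h_J=\pr_JF$, and so $F=(\pr_J\iota\tilde h_J)_{J\in\cJ}$. This expresses $F$ as the result of applying a monotone operation of arity $|\cJ|\leq k$ to members of~$\cG$. Hence $F\in\cG$, contrary to Proposition~\ref{prop:core}.
\end{proof}

The converse of Theorem~\ref{thm:intervals} is false. Consider the five-element poset consisting of two minimal elements, two incomparable elements above both of them, and a top. Its closed intervals are lattices, yet its clone is not finitely generated \cite{ZadSP}. A characterisation for posets without bounds will therefore need further conditions, and we do not obtain one here.

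\end{document}
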